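\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}}

\begin{document}
\title[Growth of Sobolev norms for NLS]{Growth of Sobolev norms for the nonlinear
Schr\"odinger equation in the whole space and in an exterior domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 35B65}
\keywords{Nonlinear Schr\"odinger equation, growth of Sobolev norms, local
smoothing, non-trapping obstacles}

\begin{abstract}
We prove that the higher Sobolev norms of an $H^1$-bounded solution of the
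nonlinear Schr\"odinger equation on $\R^n$ grow more slowly than any power of
time. The result holds for every energy-subcritical polynomial nonlinearity whose
lowest power is at least mass-critical, with either sign and with a potential. It
requires no smallness, symmetry or scattering. In dimensions two and three the
bound is $\exp(C\sqrt{\log t})$ when there is no potential, and sub-polynomial
growth also holds outside any non-trapping obstacle. The main tool is a local
smoothing estimate whose weight is the solution itself, with a gain of derivatives
that persists over very long times.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $\Omega$ be $\R^n$ or the exterior of an obstacle, and consider
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=V(x)u+g(|u|^2)u & \text{in }\Omega\times(0,\infty),\\
u=0 & \text{on }\partial\Omega\times(0,\infty),\\
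u(0)=u_0 & \text{in }\Omega.
\end{cases}
\end{equation}
Here $V$ is a real Schwartz function on $\R^n$, and
\begin{equation}\tag{N}
\boxed{\parbox{0.8\textwidth}{$n\in\{1,2,3\}$ and $g$ is a real polynomial with
$g(0)=0$. If $n=3$, then $\deg g\le1$. If $n=1$, then $g'(0)=0$.}}
\end{equation}
No sign is imposed on $V$ or on $g$. We study the solutions that satisfy
\begin{equation}\tag{B}
\boxed{u\in C([0,\infty);H^1_0(\Omega)),\qquad \sup_{t\ge0}\|u(t)\|_{H^1}\le E.}
\end{equation}
When the leading coefficient of $g$ is positive, conservation of mass and energy
gives this bound for all data. Such solutions need not scatter: a potential well,
or the choice $g(\rho)=\rho^2-\rho$ in the plane, produces standing waves.

The conservation laws say nothing about the $H^s$ norms with $s>1$, whose growth
measures the transfer of energy to small scales. Bourgain proved a bound
$O(t^\varepsilon)$ for linear equations with smooth time-dependent potentials
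\cite{Bo99}. With tori mainly in mind, he suggested that nonlinear solutions also
grow more slowly than any power \cite{Bo00}. The Euclidean form of the problem is
as follows.

\medskip\noindent\textbf{Question $\mathcal A$ -- [Sub-polynomial growth]:}
\textit{Let $\Omega=\R^n$ and $u_0\in H^s$, $s>1$. Does \textup{(B)} imply that
$\|u(t)\|_{H^s}=O(t^\varepsilon)$ for every $\varepsilon>0$?}

\medskip
The problem also makes sense in the geometry
\begin{equation}\tag{H}
\boxed{\parbox{0.8\textwidth}{$n\in\{2,3\}$ and $\Omega=\R^n\setminus\Theta$ is
connected, where $\Theta\ne\emptyset$ is compact, smooth and non-trapping.}}
\end{equation}
No Morawetz inequality is known at this level of generality, so that scattering is
not available even for the defocusing cubic equation.

\medskip\noindent\textbf{Question $\mathcal B$ -- [Exterior problem]:}
\textit{Is the growth still sub-polynomial under \textup{(H)}?}

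\medskip
We answer both questions affirmatively, the second one in $H^2$ and, for smooth
solutions, in every $H^s$.

\subsection{Previous works}
Iterating the local theory gives exponential bounds. Polynomial bounds go back to
Bourgain \cite{Bo96} and Staffilani \cite{St}. For the cubic equation in the
plane, Colliander, Delort, Kenig and Staffilani \cite{CDKS} obtained
$t^{\frac23(s-1)+}$. Sohinger \cite{So1,So2} treated cubic and Hartree equations
on the line and in the plane, and Planchon, Tzvetkov and Visciglia \cite{PTV}
treated compact manifolds. Large growth does occur on $\mathbb T^2$ \cite{CKSTT},
and there are unbounded orbits on $\R\times\mathbb T^d$, $d\ge2$ \cite{HPTV}.

Uniform bounds are known in two situations. The first is complete integrability;
see Koch and Tataru \cite{KT} for the cubic equation on the line. The second is
scattering with global Strichartz bounds, as in \cite{GV,Do} and, outside
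star-shaped obstacles, in \cite{PV}. For solutions that do not scatter, Tao
\cite{Ta04,Ta07} proved asymptotic regularity or compactness of the non-radiating
part, for radial solutions in dimension three and in dimensions $n\ge5$. The
remainder is controlled there only in $H^1$. Outside a general non-trapping
obstacle, the Cauchy theory is due to Burq, G\'erard and Tzvetkov \cite{BGT} and
to Anton \cite{An}; see also \cite{PV,BSS}.

We know of no earlier sub-polynomial bound for general large solutions of
\eqref{nls} outside the integrable and scattering cases.

Our starting point is a paper of Capistrano--Filho, Rosier and Zhang \cite{CRZ} on
exact controllability in exterior domains. They use local smoothing, instead of a
multiplier with a sign, to make the unobserved bounded region a lower order term
\cite[Lemma 3.3]{CRZ}. They then iterate the gain to show that solutions which are
invisible from infinity are more regular \cite[Lemma 4.5]{CRZ}. That paper does
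not study long time behaviour.

\subsection{Main results}

\begin{theorem}[Whole space]\label{thm1}
Assume \textup{(N)}, and let $\Omega=\R^n$ and $s>1$. Let $u$ solve \eqref{nls}
and satisfy \textup{(B)}, with $u_0\in H^s$. For every $\varepsilon>0$ there is
$C=C(n,g,V,E,s,\varepsilon)$ such that
\begin{equation}\label{main}
\|u(t)\|_{H^s}\le C(1+t)^\varepsilon\,(1+\|u_0\|_{H^s}),\qquad t\ge0.
\end{equation}
If $n\in\{2,3\}$ and $V=0$, then $(1+t)^\varepsilon$ may be replaced by
$\exp\big(C\sqrt{\log(2+t)}\big)$.
\end{theorem}

\begin{theorem}[Exterior domain]\label{thm2}
Assume \textup{(N)} and \textup{(H)}. Let
$u\in C([0,\infty);H^2(\Omega))\cap C^1([0,\infty);L^2(\Omega))$ solve \eqref{nls}
and satisfy \textup{(B)}. Then $\|u(t)\|_{H^2}=O(t^\varepsilon)$ as $t\to\infty$,
for every $\varepsilon>0$. If $u\in C^\infty([0,\infty);H^j(\Omega))$ for all $j$,
the same bound holds in every $H^s(\Omega)$.
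\end{theorem}

Among the energy-subcritical equations $iu_t+\Delta u=\pm|u|^{2\ell}u$ with
$\ell\in\{1,2,\dots\}$, only the cubic equation on the line violates (N). Since it
is covered by \cite{KT}, we obtain the following.

\begin{corollary}[Pure powers]
Question $\mathcal A$ has a positive answer for every energy-subcritical equation
$iu_t+\Delta u=\pm|u|^{2\ell}u$ on $\R^n$, with $\ell$ a positive integer.
\end{corollary}

\subsection{Novelty and main ingredients}
In our problem the unobserved region of \cite{CRZ} is replaced by the region that
carries the mass of $u$. It moves, splits and spreads in an unknown way.

\begin{itemize}
\item[(i)] \emph{Smoothing along the mass.} We prove a local smoothing estimate on
$[0,T]$ with weight $|u|$, which gains a fixed fraction of a derivative and loses
only a power of $\log T$ (Proposition \ref{mass}). We follow the quantiles of a
marginal of $|u|^2$. Most of them are slow, so that a high frequency wave crosses
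them quickly, and the others carry little mass. Weights built from the solution
appear in the bilinear virial identities of Planchon and Vega \cite{PV}. The
selection of slow curves by a maximal function is the Lipschitz truncation of
Acerbi and Fusco \cite{AF}.

\item[(ii)] \emph{Iterating the gain.} The trivial bound for our space-time norms
is $T^{1/2}$. Each passage to a higher frequency improves it by a negative power
of the frequency, and the factor $T^{1/2}$ is paid only once. This recursion
resembles the long time Strichartz estimates of Dodson \cite{Do}, but we assume no
compactness. In dimension one we add an induction on the time scale. There we use
frequency localized densities and translation invariant norms, as Ifrim and Tataru
do in \cite{IT}.

\item[(iii)] \emph{Obstacles.} Outside an obstacle, products do not respect
spectral localization, so we filter in time instead. The geometry enters only
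through the linear estimates of \cite{BGT,BSS}. They are combined with (i) by the
cut-off argument of Staffilani and Tataru \cite{StT}.
\end{itemize}

\subsection{Organization of the paper}
The linear tools are in Section \ref{S2}, and smoothing along the mass is proved
in Section \ref{S3}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections
\ref{S4} and \ref{S5}. Section \ref{S6} describes what remains open.

\section{Linear estimates}\label{S2}

Throughout, $T\ge3$ and
\[
q:=2+\frac1{\log T}\in(2,3).
\]
Since $T^{1/2-1/q}\le2$, the $L^q(0,T)$ norm controls the $L^2(0,T)$ norm
uniformly in $T$. Implicit constants may depend on $\Omega,g,V,E$ and on the fixed
parameters of each proof, but never on $T$ or on a frequency. We write
\[
A\lessapprox B\qquad\text{if}\qquad A\le C(\log T)^CB.
\]
Under (H), $\Delta$ is the Dirichlet Laplacian. In all cases $H^\sigma_D$ has the
norm $\|(1-\Delta)^{\sigma/2}\cdot\|_{L^2}$. On $\R^n$, $P_{\le N}$ is the Fourier
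multiplier $\vartheta(\xi/N)$, where $\vartheta$ is smooth and radial,
$0\le\vartheta\le1$, $\vartheta=1$ for $|\xi|\le1$ and $\vartheta=0$ for
$|\xi|\ge2$. Its kernel is $K_N$, and
\[
P_{>N}:=1-P_{\le N},\qquad u_N:=P_{\le N}u,\qquad u^N:=P_{>N}u.
\]

\begin{proposition}[Estimates on $\R^n$]\label{free}
If $n=1$, then $\|e^{it\Delta}f\|_{L^6(\R^2)}\lesssim\|f\|_{L^2}$. If
$n\in\{2,3\}$, $\frac2q+\frac nr=\frac n2$, $\zeta\in C_0^\infty(\R^n)$ and
$\sigma\ge0$, then
\begin{align}
\|e^{it\Delta}f\|_{L^q(\R;L^r)}&\lessapprox\|f\|_{L^2},\label{str}\\
\|\zeta e^{it\Delta}f\|_{L^2(0,T;H^{\sigma+1/2})}&\lessapprox\|f\|_{H^\sigma}.
\label{kato}
\end{align}
\end{proposition}

These estimates are classical. The $TT^*$ proof of \eqref{str} uses the
Hardy--Littlewood--Sobolev inequality for the kernel $|t|^{-2/q}$, whose constant
is $O((q-2)^{-1})$. For frequencies $|\xi|\ge1$, \eqref{kato} holds globally in
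time \cite{KPV}. For bounded frequencies it follows from \eqref{str}.

\begin{proposition}[{Christ--Kiselev, \cite{CK}, \cite[Lemma 3.1]{SS}}]\label{ck}
Let $X,Y$ be Banach spaces and $2<p\le6$. If $G\mapsto\int_IK(t,s)G(s)\,ds$ has
norm $A$ from $L^2(I;X)$ to $L^p(I;Y)$, then the operator with kernel
$\1_{s<t}K(t,s)$ has norm at most $CA/(p-2)$.
\end{proposition}

When the kernel contains unbounded weights, we apply this to their truncations and
pass to the limit.

\begin{proposition}[Estimates in exterior domains]\label{ext}
Assume \textup{(H)} and let $\zeta\in C_0^\infty(\R^n)$. Let $p=4$ if $n=3$, and
$2<p<\infty$ if $n=2$. Then
\begin{align}
\|\zeta e^{it\Delta}f\|_{L^2(\R;H^1_0)}&\lesssim\|f\|_{H^{1/2}_D},\label{bgt}\\
\|e^{it\Delta}f\|_{L^p(0,1;L^\infty)}&\lesssim\|f\|_{H^1_0}.\label{bss}
\end{align}
\end{proposition}

Estimate \eqref{bgt} is contained in \cite[Proposition 2.7]{BGT}. Estimate
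\eqref{bss} follows from \cite[Proposition 2.11]{BGT} if $n=2$, and is proved in
\cite[Section 5]{BSS} if $n=3$; see also \cite[Lemma 3.8]{CRZ}.

The last tool says that a fast wave spends little time on a slow hyperplane. We
write $x=(x_1,x')$.

\begin{lemma}[Moving hyperplanes]\label{curve}
Let $L\ge1$, and let $X$ be a measurable real function on a measurable set
$\mathcal T\subset\R$, with
\[
X(t)-X(s)\le\tfrac L4(t-s)\qquad\text{whenever }t-s\ge L^{-2}.
\]
If $\widehat f$ is supported in $\{L/2\le\xi_1\le2L\}$, then
\[
\int_{\mathcal T}\|(e^{it\Delta}f)(X(t),\cdot)\|^2_{L^2_{x'}}\,dt
\lesssim L^{-1}\|f\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}
By unitarity in $x'$ we may take $n=1$. Choose a real
$\vartheta_1\in C_0^\infty((\frac14,4))$ equal to $1$ on $[\frac12,2]$. The $TT^*$
kernel is $\mathcal K(t-s,X(t)-X(s))$, where
\[
\mathcal K(t,x)=\frac1{2\pi}\int e^{ix\xi-it\xi^2}\vartheta_1(\xi/L)^2\,d\xi.
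\]
We always have $|\mathcal K|\lesssim L$. If $t\ge L^{-2}$ and $x\le Lt/4$, then
$2t\xi-x\ge Lt/4$ on the support, and two integrations by parts give
$|\mathcal K|\lesssim L(L^2t)^{-2}$. The kernel is Hermitian, so it is
$O(L(1+L^2|t-s|)^{-2})$ for all $t,s\in\mathcal T$. Schur's test concludes the
proof.
\end{proof}

\section{Local smoothing along the mass}\label{S3}

Put $\F(u):=Vu+g(|u|^2)u$ and $\ell:=\max(1,\deg g)$, and define
\[
a[u]:=\begin{cases}|V|^{1/2}+|u|+|u|^\ell,& n=2,3,\\
|V|^{1/2}+|u|^2,& n=1.\end{cases}
\]
For $u$ and $U$ bounded in $H^1$, assumption (N) gives
\begin{equation}\label{lip}
|\F(u)-\F(U)|\lesssim(a[u]+a[U])^2|u-U|.
\end{equation}
Moreover, $a[u]$ is bounded in $L^m$ for $2\le m\le6$, and a product of at most
$2\ell+1$ functions of $H^1$ belongs to $L^2$. We write $a:=a[u]$.

Every solution satisfying (B), extended by zero to $\R^n$, obeys
\begin{equation}\label{cont}
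\frac d{dt}\int\phi|u|^2\,dx=2\int\nabla\phi\cdot
\operatorname{Im}(\overline u\nabla u)\,dx
\end{equation}
for real $\phi\in C^1(\R^n)$ with $\phi$ and $\nabla\phi$ bounded. In the rest of
this section $n\in\{2,3\}$ and
\[
\gamma:=\frac1{240(\ell+2)}.
\]

\subsection{The whole space}

\begin{proposition}\label{mass}
Let $u\in C([0,T];H^1(\R^n))$ satisfy \eqref{cont} and $\|u(t)\|_{H^1}\le E$. Then
\[
\|a\,e^{it\Delta}f\|_{L^q(0,T;L^2)}\lessapprox\|f\|_{H^{-2\gamma}}.
\]
\end{proposition}

\begin{proof}
Let $v=e^{it\Delta}f$ and $m:=nq/2\in(2,\frac92)$. By \eqref{str} and H\"older's
inequality, any function $c(t,x)$ satisfies
\begin{equation}\label{crude}
\|cv\|_{L^qL^2}\lessapprox\|c\|_{L^\infty L^m}\|f\|_{L^2}.
\end{equation}
This handles the frequencies $|\xi|\le2$. Each shell $L\le|\xi|<2L$, with $L\ge2$
dyadic, splits into $2n$ pieces on each of which one of the $\pm\xi_j$ is at least
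$L/2$. By symmetry and summation, it suffices to prove that
\[
\|av\|_{L^qL^2}\lessapprox L^{-4\gamma}
\]
when $\|f\|_{L^2}=1$ and $\widehat f$ is supported in $\{L/2\le\xi_1\le2L\}$.

\step{1}{Reduction to low frequencies of $u$.}
Let $M:=L^{24\gamma}$, so that $M^{\ell+2}=L^{1/10}$. Since
$\|u_M\|_{L^\infty}\lesssim M$,
\[
a\lesssim|V|^{1/2}+M^\ell|u_M|+\big(|u^M|+|u^M|^\ell\big).
\]
By Bernstein's inequality, the $L^m$ norm of the last term is $O(M^{-2/m})$ if
$n=2$, and $O(M^{1/2-3/m})$ if $n=3$. Both are $O(M^{-1/6})=O(L^{-4\gamma})$, so
\eqref{crude} handles this term.

Set
\[
k(x_1):=(1+x_1^2)^{-1},\qquad \mu(t,x_1):=\int k(x_1-y_1)|u(t,y)|^2\,dy.
\]
We have $|u_M|^2\lesssim|K_M|*|u|^2$, $|K_M(y)|\lesssim M^nk(y_1)$ and
$\int|K_M(y)|\,dy'\lesssim Mk(y_1)$. Hence
\begin{equation}\label{dom}
|u_M|^2\lesssim M^n\mu,\qquad \int|u_M|^2\,dx'\lesssim M\mu.
\end{equation}
Lemma \ref{curve} with constant $X$, together with $|V|\lesssim k(x_1)$, gives
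\begin{equation}\label{pot}
\iint|V||v|^2\,dx\,dt\lesssim L^{-1}.
\end{equation}

\step{2}{Most quantiles are slow.}
We may assume $u\not\equiv0$. By \eqref{cont}, $\mathsf m:=\int\mu\,dx_1$ is
independent of $t$. The function $\Phi(t,x_1):=\int_{-\infty}^{x_1}\mu$ is $C^1$,
with $\partial_1\Phi=\mu>0$ and
\[
\partial_t\Phi=-2\int k(x_1-y_1)\operatorname{Im}(\overline u\,\partial_1u)\,dy.
\]
For $0<\theta<\mathsf m$, define $X(t,\theta)$ by $\Phi(t,X(t,\theta))=\theta$.
Then $X$ is $C^1$, $d\theta=\mu\,dx_1$, and
\[
\int_0^{\mathsf m}|\partial_tX|\,d\theta=\int_\R|\partial_t\Phi|\,dx_1\lesssim1.
\]
Let $\tau$ range over the numbers $2^jL^{-2}\le2T$, $j\ge0$, and put
\[
S(t,\theta):=\sum_\tau\frac1\tau\int_{[0,T]\cap[t-\tau,t+\tau]}
|\partial_sX(s,\theta)|\,ds.
\]
Then $\int S(t,\theta)\,d\theta\lesssim\log(LT)$ for every $t$. Call $(t,\theta)$
\emph{slow} if $S(t,\theta)\le L/8$. Suppose that $(t,\theta)$ is slow and that
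$|t-s|\ge L^{-2}$. Choosing $\tau\in[|t-s|,2|t-s|)$, we get
\begin{equation}\label{slow}
|X(t,\theta)-X(s,\theta)|\le\tfrac L4|t-s|.
\end{equation}
Let $\mathcal G$ be the set of $(t,x_1)$ such that $(t,\Phi(t,x_1))$ is slow, and
let $\mathcal B$ be its complement. By Chebyshev's inequality, for every $t$,
\begin{equation}\label{bad}
\int\1_{\mathcal B}\,\mu\,dx_1\lesssim L^{-1}\log(LT).
\end{equation}

\step{3}{The slow part.}
For fixed $\theta$, \eqref{slow} allows us to apply Lemma \ref{curve} on the set
of slow times. Integrating in $\theta$ gives
\[
\iint\1_{\mathcal G}\,\mu|v|^2\,dx\,dt\lesssim L^{-1}.
\]
Let $c:=|V|^{1/2}+M^\ell|u_M|\1_{\mathcal G}$. By \eqref{dom} and \eqref{pot},
$\|cv\|_{L^2L^2}\lesssim M^{\ell+2}L^{-1/2}$. Also
$\|cv\|_{L^\infty L^2}\lesssim M^{\ell+2}$. Since $q<3$, interpolation gives
$\|cv\|_{L^qL^2}\lesssim L^{1/10-1/3}$.

\step{4}{The remaining part.}
By \eqref{dom} and \eqref{bad},
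$\|u_M\1_{\mathcal B}\|_{L^2}^2\lesssim ML^{-1}\log(LT)$ at each time. Interpolate
with the $L^\infty$ bound and use $1/m>2/9$ to get
\[
\|u_M\1_{\mathcal B}\|_{L^m}\lesssim M\big(L^{-1}\log(LT)\big)^{1/m}
\lessapprox ML^{-1/5}.
\]
By \eqref{crude}, $\|M^\ell u_M\1_{\mathcal B}\,v\|_{L^qL^2}\lessapprox L^{-1/10}$.
All the contributions are therefore $\lessapprox L^{-4\gamma}$.
\end{proof}

\subsection{Exterior domains}

\begin{proposition}\label{massext}
Under the assumptions of Theorem \ref{thm2},
\[
\|a\,e^{it\Delta}f\|_{L^q(0,T;L^2(\Omega))}\lessapprox\|f\|_{H_D^{-\gamma}}.
\]
\end{proposition}

\begin{proof}
Let $\|f\|_{L^2}=1$, with $f$ localized where $L\le\sqrt{-\Delta}<2L$ for a dyadic
$L\ge2$, or where $\sqrt{-\Delta}<2$, in which case we put $L=1$. Let
$v=e^{it\Delta}f$. It suffices to show that
$\|av\|_{L^qL^2}\lessapprox L^{-2\gamma}$.

\step{1}{Two preliminary bounds.}
For real $\zeta\in C_0^\infty(\R^n)$,
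\begin{equation}\label{loc}
\|\zeta v\|_{L^2(\R;H^1)}\lesssim L^{1/2},\qquad
\|\zeta v\|_{L^2(\R;L^2)}\lesssim L^{-1/2}.
\end{equation}
The first bound is \eqref{bgt}, and it implies the second if $L=1$. If $L\ge2$,
the time frequencies of $\zeta v$ lie in $[-4L^2,-L^2]$. Plancherel's theorem and
the equation then give
\[
L^2\iint|\zeta v|^2\le\operatorname{Re}\iint\nabla v\cdot\nabla(\zeta^2\overline v)
\le\iint|\nabla(\zeta v)|^2\lesssim L.
\]

Next, on every interval $J\subset[0,\infty)$ of length one,
\begin{equation}\label{L4}
\|a\|_{L^4(J;L^\infty)}\lesssim1.
\end{equation}
Indeed, $\|\F(u)\|_{H^1_0}\lesssim1+\|u\|_{L^\infty}^{2\ell}$. By \eqref{bss} and
Duhamel's formula, the $L^{4\ell}L^\infty$ norm $Q$ of $u$ on an interval of
length $\tau\le1$ satisfies $Q\lesssim1+\tau^{1/2}Q^{2\ell}$. As
$u\in C([0,\infty);L^\infty)$, a continuity argument bounds $Q$ for a fixed small
$\tau$. This proves \eqref{L4}.

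\step{2}{Near the obstacle.}
Fix a real $\chi\in C_0^\infty(\R^n)$ equal to $1$ near $\Theta$, and let
$\rho(t):=\|\chi v(t)\|_{L^2}^2$. Then
$|\rho'|\lesssim\|\chi v\|_{L^2}\|\nabla\chi\cdot\nabla v\|_{L^2}$. By \eqref{loc},
\[
\int\rho\,dt\lesssim L^{-1},\qquad
\sum_J\sup_J\rho\le\int(\rho+|\rho'|)\,dt\lesssim1,
\]
where $J$ runs over the intervals $[j,j+1]$. Let
$\frac1p:=\frac1q-\frac14>\frac1{12}$. H\"older's inequality gives
$\sum_J\|\chi v\|^2_{L^p(J;L^2)}\lesssim L^{-2/p}$. With \eqref{L4} and
$\ell^2\subset\ell^q$, we obtain $\|a\chi v\|_{L^qL^2}\lesssim L^{-1/12}$.

\step{3}{Away from the obstacle.}
The function $z:=(1-\chi)v$ solves on $\R^n$
\[
iz_t+\Delta z=G:=-2\operatorname{div}(v\nabla\chi)+(\Delta\chi)v,
\]
and $G$ is supported in a fixed ball. By \eqref{loc},
$\|G\|_{L^2H^{-1}}\lesssim L^{-1/2}$ and $\|G\|_{L^2L^2}\lesssim L^{1/2}$. Also
$\|z(0)\|_{H^{-1}}\lesssim\|f\|_{H_D^{-1}}\lesssim L^{-1}$ and
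$\|z(0)\|_{L^2}\lesssim1$. Interpolation gives
\[
\|z(0)\|_{H^{-2\gamma}}+\|G\|_{L^2H^{-1/2-2\gamma}}\lesssim L^{-2\gamma}.
\]
The extension of $u$ by zero satisfies the hypotheses of Proposition \ref{mass}.
Combining that proposition with the dual of \eqref{kato} for $\sigma=2\gamma$, and
with Proposition \ref{ck}, we get $\|az\|_{L^qL^2}\lessapprox L^{-2\gamma}$.
\end{proof}

\subsection{Inhomogeneous estimates}
Extend $a$ by zero for $t\notin[0,T]$. A \emph{weight} is a nonnegative function
dominated by an average of translates of $a$, taken with respect to a measure of
mass $O(1)$. We allow translations in time and, if $\Omega=\R^n$, in space. For an
interval $I=[t_0,t_1]\subset[0,T]$ and a weight $b$, put
\[
\|z\|_b:=\|z\|_{L^\infty(I;L^2)}+\|bz\|_{L^2(I\times\Omega)},\qquad
\D R(t):=\int_{t_0}^te^{i(t-s)\Delta}R(s)\,ds.
\]

\begin{corollary}\label{duh}
Let $u$ be as in Proposition \ref{mass} or Proposition \ref{massext}. Let $b,b'$
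be weights and let $\Pi$ be a bounded function of $\Delta$. Then
\begin{equation}\label{d1}
\|e^{i(t-t_0)\Delta}f\|_{b'}\lessapprox\|f\|_{L^2},\qquad
\|\D R\|_{b'}\lessapprox\|R\|_{L^1(I;L^2)}.
\end{equation}
If $|R|\lesssim b|G|$, then
\begin{equation}\label{d2}
\|\D\Pi R\|_{b'}\lessapprox\|\Pi\|_{H^\gamma_D\to L^2}\|G\|_{L^2(I\times\Omega)}.
\end{equation}
\end{corollary}

\begin{proof}
By translation invariance and Minkowski's inequality, every weight satisfies
$\|be^{it\Delta}f\|_{L^q(I;L^2)}\lessapprox\|f\|_{H_D^{-\gamma}}$. The same then
holds with $L^2(I)$ in place of $L^q(I)$, which gives \eqref{d1}. By duality, for
every interval $J\subset I$,
\[
\Big\|\int_Je^{-is\Delta}R(s)\,ds\Big\|_{H^\gamma_D}\lessapprox\|G\|_{L^2}.
\]
This bounds $\D\Pi R$ in $L^\infty L^2$. Composing it with the $L^qL^2$ estimate
for $b'$ and applying Proposition \ref{ck} bounds $b'\D\Pi R$ in $L^qL^2$, hence
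in $L^2L^2$.
\end{proof}

\section{Growth in the whole space}\label{S4}

For an interval $I=[t_0,t_1]$ and $N\ge1$, set
\[
Y(N,I):=\|u^N\|_{L^\infty(I;L^2)}
+\sup_{y\in\R^n}\|a(t,x+y)u^N\|_{L^2(I\times\R^n)}.
\]
If $n=1$, we add $\|u^N\|_{L^6(I\times\R)}$ to this quantity. By (B) and the
embedding of $H^1$ in $L^6$,
\begin{equation}\label{triv}
Y(N,[0,T])\lesssim T^{1/2}.
\end{equation}
Let $\Lambda:=4\ell+2$ and $\mathsf v(N):=\|\widehat V\|_{L^1(|\xi|\ge N)}$. This
quantity decays faster than any power of $N$.

The function $g(|u_N|^2)u_N$ has frequencies at most $\Lambda N$. Therefore
\begin{equation}\label{hi}
(i\partial_t+\Delta)u^{\Lambda N}
=P_{>\Lambda N}\big(\F(u)-\F(u_N)\big)+O_{L^2}(\mathsf v(N)).
\end{equation}
By \eqref{lip} and Jensen's inequality,
\begin{equation}\label{bN}
|\F(u)-\F(u_N)|\lesssim b_N^2|u^N|,\qquad b_N:=a+|K_N|*a.
\end{equation}
Minkowski's inequality gives $\|b_Nu^N\|_{L^2(I\times\R^n)}\lesssim Y(N,I)$. We
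shall deduce that, for $|I|\le T$,
\begin{equation}\label{rec}
Y(\Lambda N,I)\lessapprox\|u^{\Lambda N}(t_0)\|_{L^2}+N^{-\gamma}Y(N,I)
+T\,\mathsf v(N).
\end{equation}
We first explain why this inequality suffices.

\begin{lemma}[Iteration]\label{iter}
Let $\gamma>0$, $s>1$ and $I=[0,T]$. Suppose that \eqref{rec} holds with the
constant $\lambda=C(\log T)^C\ge1$ for all $N\ge N_0$. Suppose also that
\[
N_0^{\gamma/2}\ge2\Lambda^s\lambda,\qquad
TN^{s+1}\mathsf v(N)\le1\quad\text{for }N\ge N_0.
\]
Then
\[
\sup_{t\in I}\|u(t)\|_{H^s}\lesssim N_0^s\,e^{C\sqrt{\log T}}
+\lambda(1+\|u_0\|_{H^s}).
\]
\end{lemma}

\begin{proof}
Put $N_j:=\Lambda^jN_0$, $y_j:=N_j^sY(N_j,I)$ and
$c_j:=N_j^s\|P_{>N_j}u_0\|_{L^2}$. Then $\sum c_j^2\lesssim\|u_0\|_{H^s}^2$, and
\eqref{rec} gives
\[
y_{j+1}\le\tfrac12N_j^{-\gamma/2}y_j+C\lambda(c_{j+1}+\Lambda^{-j}).
\]
Iterating and using \eqref{triv}, we find
\[
y_j\lesssim2^{-j}\Lambda^{-\gamma j(j-1)/4}N_0^sT^{1/2}
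+\lambda\sum_{i=1}^j2^{i-j}(c_i+\Lambda^{-i}).
\]
Choose an integer $J\lesssim\sqrt{\log T}$ with
$\Lambda^{\gamma J(J-1)/4}\ge T^{1/2}$. By Young's inequality,
\[
\Big(\sum_{j\ge J}y_j^2\Big)^{1/2}\lesssim N_0^s+\lambda(1+\|u_0\|_{H^s}).
\]
Finally, $\|u(t)\|_{H^s}\lesssim N_J^s+(\sum_{j\ge J}y_j^2)^{1/2}$.
\end{proof}

\subsection{Dimensions two and three}

\begin{proof}[Proof of Theorem \ref{thm1} for $n\in\{2,3\}$]
Apply Corollary \ref{duh} to \eqref{hi}, with $\Pi=P_{>\Lambda N}$, $b=b_N$,
$G=b_Nu^N$ and $b'$ any translate of $a$. This proves \eqref{rec} on $[0,T]$ for
every $N\ge1$. In Lemma \ref{iter} we may take $N_0=C_\delta T^\delta$ for any
$\delta>0$, which gives \eqref{main}. If $V=0$, we may take $N_0=C(\log T)^C$,
which gives the stronger bound.
\end{proof}

\subsection{Dimension one}
Here \eqref{crude} is not available for $q$ close to $2$. We control the high
frequencies of the weight by an induction on the length of the time interval.

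\begin{lemma}\label{oned}
Let $n=1$. There is $\Lambda_0$ such that the following holds for every $K\ge0$
and all $N$ large in terms of $K$. If $|I|\le N^K$ and
\[
Y(N',I)\le N^{-1/4}\qquad\text{for all }N'\in[N/\Lambda_0,N],
\]
then \eqref{rec} holds with $\gamma=\frac12$ and $T=\max(3,|I|)$.
\end{lemma}

\begin{proof}
Let $k$ be the convolution of $(1+x^2)^{-1}$ with a nonzero, nonnegative Schwartz
function whose Fourier transform is supported in $[-1,1]$. Then $k$ is comparable
to $(1+x^2)^{-1}$. The function $\phi(x):=\int_{-\infty}^xk$ is bounded, and its
Fourier transform is supported in $[-1,1]$. For $M\ge1$, put
\[
\Phi:=\phi*|u_M|^2+\phi,\qquad \mu:=\partial_x\Phi=k*|u_M|^2+k>0.
\]
The equation for $u_M$ gives
\[
\partial_t\Phi=-2k*\operatorname{Im}(\overline{u_M}\,\partial_xu_M)+\mathcal E,
\qquad
\mathcal E:=2\phi*\operatorname{Im}\big(\overline{u_M}\,P_{\le M}\F(u)\big).
\]
Since $u_M=P_{\le2M}u_M$, we have $k*|\partial_xu_M|^2\lesssim M^2\,k*|u_M|^2$. By
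the Cauchy--Schwarz inequality, there is an absolute constant $C_1\ge1$ such that
\begin{equation}\label{drift}
|\partial_t\Phi|\le C_1M\mu+\mathcal E_*(t),\qquad
\mathcal E_*(t):=\sup_x|\mathcal E(t,x)|.
\end{equation}
We choose $M:=N/(4C_1)$, $M':=M/(4\Lambda)$ and $\Lambda_0:=16C_1\Lambda$.

\step{1}{The error is integrable in time.}
Fix $x$ and let $\Psi:=\phi(x-\cdot)$. As $\overline u\F(u)$ is real,
\[
\mathcal E(t,x)=2\operatorname{Im}\int\overline Z\,\F(u)\,dy,\qquad
Z:=(P_{\le M}\Psi P_{\le M}-\Psi)u.
\]
The operator in brackets annihilates $u_{M'}$, and its range has frequencies
$|\xi|\ge M-2$. The first fact gives $|Z|\lesssim\nu*|u^{M'}|$, where
$\nu:=\delta_0+|K_M|*|K_M|$. The second shows that $Z$ is orthogonal to
$g(|u_{M'}|^2)u_{M'}$, and that its pairing with $Vu_{M'}$ is $O(\mathsf v(M/4))$.
By \eqref{bN}, uniformly in $x$,
\[
|\mathcal E(t,x)|\lesssim\int b_{M'}^2\,|u^{M'}|\,\big(\nu*|u^{M'}|\big)\,dy
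+\mathsf v(M/4).
\]
The Cauchy--Schwarz and Minkowski inequalities now yield
\[
\int_I\mathcal E_*\,dt\lesssim Y(M',I)^2+N^K\mathsf v(M/4)\lesssim1.
\]

\step{2}{Smoothing.}
Let $\widetilde\Phi:=\Phi+\int_{t_0}^t\mathcal E_*$, so that
$0<\widetilde\Phi\lesssim1$. By \eqref{drift}, $\widetilde\Phi$ is nondecreasing
along the lines of velocity $C_1M=N/4$. Define $X(t,\theta)$ by
$\widetilde\Phi(t,X)=\theta$, at the times when this equation has a solution. Then
\[
X(t,\theta)-X(s,\theta)\le\tfrac N4(t-s)\qquad\text{for }t>s.
\]
Apply Lemma \ref{curve} with $L=2^jN$, integrate in $\theta$, and sum over
$j\ge0$. Negative frequencies are treated by the reflection $x\mapsto-x$. For
$v=e^{it\Delta}f$, with $\widehat f$ supported in $\{|\xi|\ge N\}$, we obtain
\[
\int_I\int\mu|v|^2\,dx\,dt\lesssim N^{-1}\|f\|_{L^2}^2.
\]
On an interval $J$ of length one,
$\|u_M\|_{L^\infty(J)}^4\lesssim\|u_M\|^2_{L^2(J)}\|u_M\|^2_{H^1(J)}$. Hence
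$|V|+|u_M|^4\lesssim\mu$, and $a\lesssim\mu^{1/2}+|u^M|^2$. It follows that
\begin{equation}\label{k1}
\|av\|_{L^2(I\times\R)}\lesssim N^{-1/2}\|f\|_{L^2}
+\|u^M\|_{L^6(I\times\R)}^2\|v\|_{L^6}\lesssim N^{-1/2}\|f\|_{L^2}.
\end{equation}

\step{3}{Conclusion.}
Estimate \eqref{k1} also holds for the spatial translates of $a$, and hence for
$b_N$. By duality, for every interval $J\subset I$,
\[
\Big\|\int_Je^{-is\Delta}P_{>\Lambda N}\big(\F(u)-\F(u_N)\big)\,ds\Big\|_{L^2}
\lesssim N^{-1/2}Y(N,I).
\]
Since $a$ is bounded, \eqref{k1} also gives
$\|av\|_{L^q(I;L^2)}\lesssim\|f\|_{L^2}$. Every term in \eqref{hi} has frequencies
at least $N$. Duhamel's formula, the $L^6$ Strichartz estimate, and Proposition
\ref{ck} with $p=q$ and $p=6$ therefore give \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} for $n=1$]
We claim that for every $K\ge0$ and all $N$ large in terms of $K$,
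\begin{equation}\label{HK}
Y(N,I)\le N^{-1/2}\qquad\text{whenever }|I|\le N^K.
\end{equation}
For $K=0$ this follows from $\|u^N\|_{L^2}\lesssim N^{-1}$ and
$\|u^N\|_{L^6}\lesssim N^{-2/3}$.

Assume \eqref{HK} for some $K$, and let $|I|\le N^{K+1/4}$. For
$N'\in[N/(\Lambda\Lambda_0),N]$, cut $I$ into $O(N^{1/4})$ intervals of length at
most $(N')^K$. This gives
\[
Y(N',I)\lesssim N^{1/8}N^{-1/2}=N^{-3/8}.
\]
Lemma \ref{oned} thus applies with $N/\Lambda$ and $K+1$ in place of $N$ and $K$.
It yields
\[
Y(N,I)\lesssim(\log N)^C\big(N^{-1}+N^{-7/8}\big),
\]
which is at most $N^{-1/2}$ for large $N$. So \eqref{HK} holds for $K+\frac14$,
and the claim follows.

Now let $\delta>0$ and $N_0=C_\delta T^\delta$, with $C_\delta$ large. By
\eqref{HK} with $K=1/\delta$ and Lemma \ref{oned}, \eqref{rec} holds on $[0,T]$
for all $N\ge N_0$. Lemma \ref{iter} then gives \eqref{main}.
\end{proof}

\section{Growth in an exterior domain}\label{S5}

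Let $u$ be as in Theorem \ref{thm2}, and put $w:=\partial_tu$. Constants may now
depend on the restriction of $u$ to $[0,1]$. On that interval $u$ is bounded,
because $H^2\subset L^\infty$. The norms $\|\cdot\|_b$ and the operator $\D$ refer
to $I=[1,T]$.

\subsection{Filtering in time}
Given an integer $m\ge1$, choose a real $\varphi\in C_0^\infty((0,1))$ with
$\int\varphi=1$ and $\int\sigma^j\varphi\,d\sigma=0$ for $1\le j<m$. For
$0<h\le\frac12$ and $t\ge\frac12$, define
\[
A_hf(t):=\int_0^1\varphi(\sigma)f(t-h\sigma)\,d\sigma,\qquad D_h:=1-A_h.
\]
These operators commute with $\partial_t$ and $\Delta$. By Taylor's formula and
(B),
\begin{equation}\label{tay}
\|D_hf(t)\|_{L^2}\lesssim h^j\sup_{[t-h,t]}\|\partial_t^jf\|_{L^2}\quad(j\le m),
\qquad \|\partial_t^jA_hu\|_{H^1}\lesssim h^{-j}\quad(j\ge0).
\end{equation}
Set $\beta:=\gamma/8$.

\begin{lemma}\label{filter}
Let $b,b'$ be weights, and suppose that $|R|\lesssim b|G|$ on
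$[\frac12,T]\times\Omega$. Then
\[
\|\D D_hR\|_{b'}\lessapprox h^\beta\|G\|_{L^2((1/2,T)\times\Omega)}.
\]
\end{lemma}

\begin{proof}
Normalize $\|G\|_{L^2}=1$. Let $L:=h^{-1/8}$ and $P:=\1_{[0,L]}(\sqrt{-\Delta})$.
Applying \eqref{d2} to the time translates of $R$ gives
\[
\|\D(1-P)D_hR\|_{b'}\lessapprox L^{-\gamma}=h^\beta.
\]
For the remaining part, let $\psi(\sigma):=\int_\sigma^1\varphi$ and
$\widetilde R(t):=\int_0^1\psi(\sigma)PR(t-h\sigma)\,d\sigma$. Then
$PD_hR=h\,\partial_t\widetilde R$. An integration by parts in time gives
\begin{equation}\label{ibp}
\D PD_hR=h\widetilde R(t)-he^{i(t-1)\Delta}\widetilde R(1)
+ih\,\D\Delta\widetilde R.
\end{equation}
Weights are bounded in $L^\infty L^3$, and $L^{6/5}\subset H^{-1}$. Hence
$\|PR(t)\|_{H^1}\lesssim L^2\|G(t)\|_{L^2}$, so that
\[
\|\widetilde R\|_{L^2H^1}\lesssim L^2,\qquad
\|\widetilde R\|_{L^\infty H^1}\lesssim h^{-1/2}L^2.
\]
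By the embedding $H^1\subset L^6$ and \eqref{d1}, the first two terms of
\eqref{ibp} have norm $\lessapprox h^{1/2}L^2=h^{1/4}$. By \eqref{d2} with
$\Pi=\Delta P$, the third has norm $\lessapprox hL^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Fix $\varepsilon\in(0,1)$ and an integer $k\ge1$ such that $u\in C^k([0,1];L^2)$.
The value $k=1$ is always allowed. Choose successively an integer $J$, a number
$\eta>0$ and an integer $m$ such that
\begin{equation}\label{par}
\frac{J\beta}4\ge k+\frac1\varepsilon,\qquad
\eta k\le\frac\beta2,\quad(1-\eta)^J\ge\frac12,\qquad
\eta m\ge k+1+\frac1\varepsilon.
\end{equation}
We take $T$ large. Define the weight
$b_h(t):=a(t)+\int_0^1a(t-h\sigma)\,d\sigma$, and put
\[
Z(h;f):=\|D_hf\|_{L^\infty(1/2,T;L^2)}+\|b_hD_hf\|_{L^2((1/2,T)\times\Omega)}.
\]

\step{1}{Polynomial bounds.}
By (B), $Z(h;u)\lesssim T^{1/2}$. The function $w$ solves
$iw_t+\Delta w=\F'(u)w$, where $\F'$ is the real differential, and
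$|\F'(u)w|\lesssim a^2|w|$. Let $W:=\|aw\|_{L^2((0,T)\times\Omega)}$, which is
finite. Write $w=A_hw+D_hw$ on $[1,T]$, with $h=1/T$. By \eqref{tay}, \eqref{d1}
and Lemma \ref{filter},
\[
W\lessapprox T^{3/2}+T^{-\beta}W.
\]
For large $T$ the last term is absorbed, so $W\lessapprox T^{3/2}$. Corollary
\ref{duh} with $\Pi=1$, on $[0,T]$, then bounds $w$ in $L^\infty L^2$ and $bw$ in
$L^2L^2$ for every weight $b$. Consequently, for all $h\le\frac12$,
\begin{equation}\label{poly}
Z(h;u)+Z(h;w)\lessapprox T^{3/2}.
\end{equation}

\step{2}{Passing from one scale to the next.}
Let $h\le T^{-\varepsilon}$, $\kappa:=h^{1-\eta}$ and $U:=A_\kappa u$. Write
\[
\F(u)=\F(U)+R.
\]
By \eqref{tay}, $\|\partial_t^j\F(U)\|_{L^2}\lesssim\kappa^{-j}$ for every $j$.
Hence, for $j=0,1$, \eqref{par} gives
\begin{equation}\label{negl}
\|D_h\partial_t^j\F(U)\|_{L^1(1,T;L^2)}\lesssim Th^m\kappa^{-m-1}\le h^k.
\end{equation}
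By Jensen's inequality, $a[u]+a[U]+a[\kappa U_t]\lesssim b_\kappa$. We use
\eqref{lip} and the identity
$R_t=\F'(u)D_\kappa w+(\F'(u)-\F'(U))U_t$ to get
\[
|R|\lesssim b_\kappa^2|D_\kappa u|,\qquad
|R_t|\lesssim b_\kappa^2\big(|D_\kappa w|+\kappa^{-1}|D_\kappa u|\big).
\]
On $[\frac12,1]$ the weights are bounded, $\|D_hu\|_{L^2}\lesssim h^k$ and
$\|D_hw\|_{L^2}\lesssim1$. On $[1,T]$ we apply Duhamel's formula to
\[
(i\partial_t+\Delta)D_hu=D_h\F(U)+D_hR
\]
and to its time derivative. By \eqref{d1}, \eqref{negl} and Lemma \ref{filter},
\begin{align}
Z(h;u)&\lessapprox h^k+h^\beta Z(\kappa;u),\label{ru}\\
Z(h;w)&\lessapprox1+h^\beta\big(Z(\kappa;w)+\kappa^{-1}Z(\kappa;u)\big).\label{rw}
\end{align}

\step{3}{Iteration.}
Put $z(h):=h^{-k}Z(h;u)+Z(h;w)$. Since $\eta k\le\beta/2$, \eqref{ru} and
\eqref{rw} give
\[
z(h)\lessapprox1+h^{\beta/2}z(h^{1-\eta})\qquad\text{for }h\le T^{-\varepsilon}.
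\]
Let $h\le T^{-2\varepsilon}$. For $0\le j\le J$, the numbers $h^{(1-\eta)^j}$ lie
in $[h,h^{1/2}]$, so they are at most $T^{-\varepsilon}$. We may therefore iterate
$J$ times and then use \eqref{poly}. Since $T^{3/2}\le h^{-1/\varepsilon}$,
\eqref{par} gives
\begin{equation}\label{fin}
z(h)\lessapprox1+h^{J\beta/4}h^{-k}T^{3/2}\lesssim1
\qquad\text{for all }h\le T^{-2\varepsilon}.
\end{equation}

\step{4}{The $H^2$ bound.}
Let $h_0:=T^{-2\varepsilon}$. By \eqref{tay} and \eqref{fin}, for $1\le t\le T$,
\[
\|w(t)\|_{L^2}\le\|A_{h_0}w(t)\|_{L^2}+\|D_{h_0}w(t)\|_{L^2}
\lessapprox T^{2\varepsilon}.
\]
Now $\Delta u=-iw+\F(u)$ and $\|\F(u)\|_{L^2}\lesssim1$. Elliptic regularity gives
$\|u(t)\|_{H^2}\lessapprox T^{2\varepsilon}$. As $\varepsilon$ is arbitrary, the
first assertion follows.

\step{5}{Smooth solutions.}
In this case $k$ is arbitrary. Let $h_i:=2^{-i}h_0$, and write
\[
u=A_{h_0}u+\sum_{i\ge0}\big(A_{h_{i+1}}D_{h_i}-A_{h_i}D_{h_{i+1}}\big)u
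\qquad\text{on }[1,T].
\]
By \eqref{fin}, for $j<k$,
\[
\|\partial_t^ju\|_{L^\infty(1,T;L^2)}\lessapprox h_0^{-j}+\sum_ih_i^{k-j}
\lesssim T^{2j\varepsilon}.
\]
Thus every $\partial_t^ju$ grows sub-polynomially in $L^2$. We now use
\[
\Delta\partial_t^ju=-i\partial_t^{j+1}u+\partial_t^j\F(u),\qquad
\partial_t^ju\in H_0^1(\Omega).
\]
The term $\partial_t^j\F(u)$ is the sum of $\F'(u)\partial_t^ju$ and of products
of lower order time derivatives. Since $H^2\subset L^\infty$, an induction on $j$
shows that every $\partial_t^ju$ grows sub-polynomially in $H^2$. Finally,
$H^{2p}$ is an algebra for $p\ge1$. Elliptic regularity and an induction on $p$
give the same conclusion in every $H^{2p}$. \qed

\section{Concluding remarks and open problems}\label{S6}

\subsection{Scope of the results}
In the settings above, a bound on the energy rules out any polynomial growth of
the higher Sobolev norms, whatever the asymptotic behaviour of the solution. The
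proofs never identify solitons or radiation. They use that the mass is finite and
moves slowly on average, and that high frequency waves leave it behind. This last
property fails on a compact manifold, so our results say nothing about Bourgain's
problem on tori.

\subsection{Open problems}

\smallskip\noindent\textbf{(A) Uniform bounds.}
We do not prove that the $H^s$ norms stay bounded, and we know of no solution
covered by our theorems for which they are unbounded. Our argument shows that high
frequencies are emitted very slowly. Boundedness would require the emission to be
integrable in time.

\smallskip\noindent\textbf{(B) Cubic terms on the line.}
The condition $g'(0)=0$ is used in \eqref{k1}, where it makes the interaction
between waves of nearly equal velocity perturbative. Non-integrable equations on
$\R$ with a cubic term, such as the cubic--quintic equation, are not covered.

\smallskip\noindent\textbf{(C) Energy-critical nonlinearities.}
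Step 1 of the proof of Proposition \ref{mass} uses subcriticality. The
cubic--quintic equation on $\R^3$ would require a quantitative control of
concentration.

\smallskip\noindent\textbf{(D) Trapping obstacles.}
For unstable trapping, \eqref{bgt} holds at best with a loss. Since the gain in
Proposition \ref{mass} is a power of the frequency, one may expect Theorem
\ref{thm2} to survive a logarithmic loss. We have not proved this.

\end{document}
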